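\documentclass[12pt,a4paper]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\numberwithin{equation}{section}
\newcommand{\jap}[1]{\langle #1 \rangle}
\def\e{\varepsilon}
\def\k{\kappa}
\def\l{\lambda}
\def\x{\xi}
\def\y{\eta}
\def\re{\mathbb{R}}
\def\ze{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\pa{\partial}
\def\Sc{\mathfrak{S}}
\renewcommand{\Im}{\mathrm{Im}\,}
\renewcommand{\Re}{\mathrm{Re}\,}
\newcommand{\supp}{\mathrm{supp}\,}
\newcommand{\Ran}{\mathrm{Ran}\,}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{The optimal $l^p$ class for completeness of the discrete wave operators in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the wave operators of the discrete Schr\"odinger operator on $\ze^3$ exist and are complete for every square summable potential, and that the exponent $2$ cannot be increased. Uniform resolvent estimates are false for this class. We replace them by an estimate integrated over the energy, which also enlarges the known range in every dimension $d\geq4$.
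\end{abstract}

\section{Introduction}

Let $d\geq2$, and let $H_0$ be the operator on $l^2(\ze^d)$ given by
\begin{align*}
H_0u(x)=\sum_{|x-y|=1}(u(x)-u(y)).
\end{align*}
The Fourier series $\hat u(\x)=\sum_xe^{-ix\cdot\x}u(x)$, $\x\in\T^d=\re^d/2\pi\ze^d$, turns $H_0$ into multiplication by
\begin{align*}
h_0(\x)=2d-2\sum_{j=1}^d\cos\x_j.
\end{align*}
The critical values $0,4,\dots,4d$ of $h_0$ are the thresholds, and the level sets $M_\l=h_0^{-1}(\{\l\})$ are the Fermi surfaces. We put $R_0(z)=(H_0-z)^{-1}$.

Our subject is the scattering theory of $H=H_0+V$ when nothing is known about the real potential $V$ except that it lies in $l^s(\ze^d)$. The wave operators
\begin{align*}
W_\pm=\operatorname*{s-lim}_{t\to\pm\infty}e^{itH}e^{-itH_0}
\end{align*}
are called complete if their ranges equal the absolutely continuous subspace $\mathcal H_{\mathrm{ac}}(H)$. For the Laplacian on $\re^d$, $d\geq3$, Ionescu and Schlag \cite{IS} proved existence and completeness for $V\in L^s(\re^d)$ with $d/2\leq s\leq(d+1)/2$. The exponent $(d+1)/2$ comes from the Stein--Tomas theorem and the resolvent estimates of \cite{KRS}, and hence from the curvature of the sphere.

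On the lattice, the Kato--Rosenblum theorem settles $s=1$. The later results rest on bounds of the form
\begin{align}\label{unif}
\sup_{\l\in J,\ 0<|\e|\leq1}\|w_1R_0(\l+i\e)w_2\|_{B(l^2)}\leq C\|w_1\|_{l^{2s}}\|w_2\|_{l^{2s}}
\end{align}
on intervals $J$. Korotyaev and M\o ller \cite{KM} obtained completeness for $s<6/5$ when $d=3$. Taira \cite{T1}, using \cite{TT}, obtained it for $s\leq d/3$ when $d\geq4$. For $d=3$, Taira \cite{T2} proved \eqref{unif} away from the thresholds in the optimal range $s\leq5/3$, and expected completeness for $V\in l^{5/3}(\ze^3)$. The Fourier decay in \cite[Theorem 2.4]{T2} allows $s=7/4$ if the energy $6$ is also avoided. Recently Chen \cite{Ch} proved \eqref{unif} for $s<2$ when $d=4$, for $s\leq(d+2)/3$ when $d\geq5$, and for $s\leq(2d+5)/6$ away from the thresholds when $d\geq6$ is even. All these exponents are smaller than $(d+1)/2$, because the curvature of $M_\l$ vanishes. This leaves two questions:
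\begin{itemize}
\item What is the largest $s$ such that $W_\pm$ are complete for all real $V\in l^s(\ze^3)$?
\item Does the vanishing curvature, which limits \eqref{unif}, limit completeness in the same way?
\end{itemize}
We show that the answers are $s=2$ and no.

Completeness depends only on almost every energy. A potential which is adapted to a flat point of $M_\l$ must be concentrated along the normal at that point, and then it is badly adapted to most other energies. We exploit this in two ways. First, we use the analytic family of \cite{KRS} in the Schatten classes, as Frank and Sabin \cite{FS} did, but replace the pointwise bound on its kernel by Plancherel's theorem in $\l$. For $d=3$ this just misses the endpoint $s=2$. Second, we reach the endpoint by showing that the remaining waves travel in transversal directions when their energies are far apart.

To state the results, set
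\begin{align*}
s_2=\frac32,\qquad s_d=\frac{d+3}{3}\quad(d\geq3).
\end{align*}
Thus $s_d=(d+1)/2$ for $d=2,3$.

\begin{thm}\label{main}
$(i)$ $($Completeness$)$ If $V\in l^{s_d}(\ze^d)$ is real, then $W_\pm$ exist and are complete. In particular, this holds for every real $V\in l^2(\ze^3)$.

\noindent$(ii)$ $($Breakdown of completeness$)$ There is a real $V$, belonging to $l^s(\ze^d)$ for all $s>(d+1)/2$, for which $W_\pm$ exist and are not complete.
\end{thm}

The substitute for \eqref{unif} is as follows. We write $\Sc^m$ for the Schatten class.

\begin{thm}\label{resol}
$(i)$ $($Resolvent estimates at almost every energy$)$ Let $2s_d<m<\infty$, and let $J\subset\re\setminus2\ze$ be a compact interval. Then
\begin{align*}
\int_J\sup_{0<|\e|\leq1}\|w_1R_0(\l+i\e)w_2\|_{\Sc^m}^2\,d\l\leq C\|w_1\|_{l^{2s_d}}^2\|w_2\|_{l^{2s_d}}^2.
\end{align*}
For $w_1,w_2\in l^{2s_d}$, the function $w_1R_0(z)w_2$ has nontangential limits in $\Sc^m$, from each half plane, at almost every real point.

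\noindent$(ii)$ $($Exceptional energies$)$ Let $d\geq3$. If $s>(2d+5)/6$, there is $w\in l^{2s}(\ze^d)$ such that
\begin{align*}
\limsup_{\e\downarrow0}\|wR_0(\l+i\e)w\|_{B(l^2)}=\infty
\end{align*}
for a dense set of $\l$ in $[2d-2,2d+2]$. If $s>(2d+7)/6$, one can choose $w$ so that this holds for every $\l$ in that interval.
\end{thm}

\begin{rem}
For $d=2,3$, Theorem \ref{main} determines the range of $s$ exactly, including the endpoint. When $d=2$, the Fermi curves with $\l\ne4$ have nonzero curvature, so part $(i)$ is within reach of \cite{T1}. We include this case because it needs no extra work.
\end{rem}

\begin{rem}
For $d\geq3$ we have $s_d=(2d+5)/6+1/6$. By Theorem \ref{resol} $(ii)$, the estimate \eqref{unif} with $s=s_d$ is false on every subinterval of $[2d-2,2d+2]$. For $d=3$ this is the middle third of the spectrum. Hence Theorem \ref{main} $(i)$ cannot be obtained by sharpening \eqref{unif}.
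\end{rem}

\begin{rem}
A potential in $l^2(\ze^3)$ is a Hilbert--Schmidt operator. By the Weyl--von Neumann theorem, a general Hilbert--Schmidt perturbation can destroy the absolutely continuous spectrum.
\end{rem}

We close with what remains open. For $d\geq4$ we do not determine the critical exponent for completeness; it lies between $(d+3)/3$ and $(d+1)/2$. Theorem \ref{resol} locates the critical exponent for resolvent bounds at almost every energy to within $1/6$, and we expect it to be $(2d+7)/6$. This would settle $d=4$ up to the endpoint. We also do not know whether $V\in l^2(\ze^3)$ can produce singular continuous spectrum.

\section{Preliminary, reduction to an estimate of the spectral density}

Inner products are linear in the second entry, and $\|\cdot\|_p$ is the norm of $l^p$.

\subsection{From the spectral density to the wave operators}

For $\chi\in C^\infty(\T^d;[0,1])$ and $\l\notin4\ze$, let $P_\chi(\l)$ be the matrix
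\begin{align*}
P_\chi(\l;x,y)=\frac1{(2\pi)^d}\int_{M_\l}e^{i(x-y)\cdot\x}\chi(\x)\frac{d\sigma_\l(\x)}{|\nabla h_0(\x)|},\qquad x,y\in\ze^d,
\end{align*}
where $d\sigma_\l$ is the surface measure. We write $P(\l)$ when $\chi=1$. The entries are continuous in $\l$, and they are the spectral densities of $\chi(D)$ with respect to $H_0$. The matrix is positive semidefinite and increases with $\chi$.

\begin{thm}\label{key}
Let $m$ and $J$ be as in Theorem \ref{resol} $(i)$. For all finitely supported $w\geq0$,
\begin{align*}
\|wP(\cdot)w\|_{L^2(J;\Sc^m)}\leq C\|w\|_{2s_d}^2.
\end{align*}
\end{thm}

We also use the following classical criterion from stationary scattering theory; see \cite{BE}, \cite{KK} and \cite[Chapter 5]{Y2}. A proof is given in Appendix \ref{app}.

\begin{prop}\label{stat}
Let $H_1,H_2,w,\sigma$ be bounded self-adjoint operators on a separable Hilbert space, with $w$ injective and $H_2-H_1=w\sigma w$. Suppose that, for $j=1,2$ and almost every $\l$, the operator $w(H_j-\l-i\e)^{-1}w$ converges in norm as $\e\downarrow0$. Then the wave operators of the pair $H_1,H_2$ exist on $\mathcal H_{\mathrm{ac}}(H_1)$ and are complete.
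\end{prop}

\begin{proof}[Proof of Theorem \ref{resol} $(i)$, assuming Theorem \ref{key}]
Take $\beta\in C_c^\infty(\re\setminus2\ze)$ equal to $1$ near $J$. The multiplication operator $w_j$ has $\Sc^{2s_d}$ norm $\|w_j\|_{2s_d}$. Hence $w_1(1-\beta(H_0))R_0(z)w_2$ is holomorphic across $J$ with values in $\Sc^m$, and it satisfies the required bound.

For finitely supported $w_j$, put $G(\mu)=\beta(\mu)w_1P(\mu)w_2$. Then
\begin{align}\label{cauchy}
w_1\beta(H_0)R_0(z)w_2=\int\frac{G(\mu)}{\mu-z}\,d\mu.
\end{align}
Factorizing the positive matrix $P$ and using H\"older's inequality, we get
\begin{align*}
\|w_1Pw_2\|_{\Sc^m}^2\leq\big\||w_1|P|w_1|\big\|_{\Sc^m}\big\||w_2|P|w_2|\big\|_{\Sc^m}.
\end{align*}
So Theorem \ref{key} gives $\|G\|_{L^2(\re;\Sc^m)}\leq C\|w_1\|_{2s_d}\|w_2\|_{2s_d}$. By density, $G$ is defined for all $w_j\in l^{2s_d}$, and \eqref{cauchy} remains true.

For $1<m<\infty$, the space $\Sc^m$ is a UMD space, so the Hilbert transform is bounded on $L^2(\re;\Sc^m)$; see \cite[Chapter 5]{HNVW}. In each half plane, \eqref{cauchy} is therefore the Poisson integral of a function whose $L^2(\re;\Sc^m)$ norm is at most $C\|G\|_{L^2(\re;\Sc^m)}$. The Hardy--Littlewood maximal theorem gives the estimate, and the nontangential limits exist at the Lebesgue points of that function. Finally, countably many intervals $J$ cover $\re\setminus2\ze$.
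\end{proof}

\begin{proof}[Proof of Theorem \ref{main} $(i)$, assuming Theorem \ref{key}]
Set $w=|V|^{1/2}+e^{-|x|}$, $\sigma=V/w^2$ and $B_0(z)=wR_0(z)w$. Fix an integer $m>2s_d$. The regularized determinant $\det_m(I+A)$ is holomorphic in $A\in\Sc^m$, and it vanishes exactly when $I+A$ is not invertible \cite[Chapter 9]{Si}. Thus $\det_m(I+\sigma B_0(z))$ is holomorphic in $\Im z>0$, tends to $1$ as $\Im z\to\infty$, and has nontangential limits almost everywhere.

By the Lusin--Privalov theorem \cite[Chapter III]{Ko}, a holomorphic function with nontangential limit zero on a set of positive measure vanishes identically. Hence $I+\sigma B_0(\l+i0)$ is invertible for almost every $\l$. At such $\l$,
\begin{align*}
w(H-z)^{-1}w=B_0(z)(I+\sigma B_0(z))^{-1}
\end{align*}
has a norm limit. Proposition \ref{stat} applies, and $H_0$ is purely absolutely continuous.
\end{proof}

\subsection{Plancherel's theorem in the energy}

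For $s>1$, define
\begin{align*}
U_\chi(t,x)=\frac1{(2\pi)^d}\int_{\T^d}e^{ix\cdot\x-ith_0(\x)}\chi(\x)\,d\x,\qquad
A_s(\chi)=\sup_{x\in\ze^d}\int_0^\infty t^{2s-2}|U_\chi(t,x)|^2dt.
\end{align*}

\begin{prop}\label{planch}
For $\chi\in C^\infty(\T^d;[0,1])$ and finitely supported $w\geq0$,
\begin{align*}
\|wP_\chi(\cdot)w\|_{L^{2s}(\re;\Sc^{2s})}\leq C_sA_s(\chi)^{\frac1{2s}}\|w\|_{2s}^2.
\end{align*}
\end{prop}

\begin{proof}
Fix $\e>0$ and a bounded interval $I$. For $\l\in I$ and $0\leq\Re\zeta\leq s$, consider the following matrix on $l^2(\supp w)$:
\begin{align*}
F_\zeta(\l)=e^{\zeta^2}w^\zeta\big(i(H_0-\l-i\e)\big)^{-\zeta}\chi(D)w^\zeta.
\end{align*}
We use the principal branch, noting that $i(h_0-\l-i\e)$ has positive real part. If $\Re\zeta=0$, then $\|F_\zeta(\l)\|\leq|e^{\zeta^2}|e^{\pi|\zeta|/2}\leq C$. If $\Re\zeta=s$, the entries are
\begin{align*}
F_\zeta(\l;x,y)=\frac{e^{\zeta^2}}{\Gamma(\zeta)}w(x)^\zeta w(y)^\zeta\int_0^\infty e^{it\l-\e t}t^{\zeta-1}U_\chi(t,x-y)\,dt,
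\end{align*}
and $e^{\zeta^2}/\Gamma(\zeta)$ is bounded. Plancherel's theorem in $\l$ gives
\begin{align*}
\int_I\|F_\zeta(\l)\|_{\Sc^2}^2d\l\leq C_sA_s(\chi)\sum_{x,y}w(x)^{2s}w(y)^{2s}.
\end{align*}
We interpolate between $L^\infty(I;\Sc^\infty)$ and $L^2(I;\Sc^2)$. The point $\zeta=1$ corresponds to the parameter $1/s$, so
\begin{align*}
\|wR_0(\cdot+i\e)\chi(D)w\|_{L^{2s}(I;\Sc^{2s})}\leq C_sA_s(\chi)^{\frac1{2s}}\|w\|_{2s}^2,
\end{align*}
uniformly in $\e$ and $I$. As $\e\downarrow0$, the imaginary part of the matrix on the left tends to $\pi wP_\chi(\l)w$ for $\l\notin4\ze$. Fatou's lemma finishes the proof.
\end{proof}

Proposition \ref{planch} makes no reference to the curvature of $M_\l$. It remains to estimate $A_s(\chi)$, and to prove Theorem \ref{key} with it.

\section{Some oscillatory integrals}

If $\chi(\x)=\prod_j\chi_j(\x_j)$, then $U_\chi(t,x)=\prod_ju_{\chi_j}(t,x_j)$, where
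\begin{align*}
u_\psi(t,n)=\frac1{2\pi}\int_\T e^{in\theta-it(2-2\cos\theta)}\psi(\theta)\,d\theta.
\end{align*}
We use the van der Corput lemma in the form of \cite[Chapter VIII, \S1.2]{St}.

\begin{lem}\label{oned}
Let $\psi\in C^\infty(\T;[0,1])$, $t>0$ and $n\in\ze$.

\noindent$(i)$ If $|\cos\theta|\geq\k>0$ on $\supp\psi$, then $|u_\psi(t,n)|\leq C(1+\|\psi'\|_{L^1})(\k t)^{-1/2}$.

\noindent$(ii)$ If $|\sin\theta|\geq c>0$ on $\supp\psi$, then $\int_\re|u_\psi(t,n)|^2dt\leq Cc^{-1}|\supp\psi|$.

\noindent$(iii)$ For $\psi=1$ and $t\geq1$, with $\delta=\min\{1,\,|1-|n|/(2t)|\}$,
\begin{align*}
|u_1(t,n)|\leq Ct^{-1/3}(1+t^{2/3}\delta)^{-1/4}.
\end{align*}
\end{lem}

\begin{proof}
The phase $\Phi$ satisfies $\Phi'=n-2t\sin\theta$ and $\Phi''=-2t\cos\theta$, which gives $(i)$. For $(ii)$, substitute $\mu=2-2\cos\theta$ on each half circle and apply Plancherel's theorem. This bounds the integral by $C\int\psi^2|\sin\theta|^{-1}d\theta$.

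For $(iii)$, the bound $Ct^{-1/3}$ follows from $|\Phi''|+|\Phi'''|\geq2t$. So let $t^{2/3}\delta\geq1$. The arcs where $\cos^2\theta\geq\delta/2$ contribute at most $C(t\delta^{1/2})^{-1/2}=Ct^{-1/3}(t^{2/3}\delta)^{-1/4}$. On the other arcs, $1-|\sin\theta|\leq\delta/2$, so $|\Phi'|\geq t\delta$. Since $\Phi'$ is piecewise monotone, these arcs contribute at most $C(t\delta)^{-1}=Ct^{-1/3}(t^{2/3}\delta)^{-1}$.
\end{proof}

From now on, $a_j=\cos\x_j$ and $b_j=\sin\x_j$. We call $\x\in\T^d$ \emph{regular} if $\nabla h_0(\x)\neq0$ and at most one of the $a_j$ vanishes.

\begin{prop}\label{Abound}
$(i)$ Each regular point has a neighborhood on which $\chi=1$ for some $\chi\in C^\infty(\T^d;[0,1])$ with $A_{(d+1)/2}(\chi)<\infty$.

\noindent$(ii)$ Let $d\geq4$ and $\chi(\x)=\psi(\x_d)$, where $\psi\in C^\infty(\T;[0,1])$ and $\sin\theta\cos\theta\neq0$ on $\supp\psi$. Then $A_{(d+3)/3}(\chi)<\infty$.
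\end{prop}

\begin{proof}
$(i)$ At a regular point there is an index $i$ such that $b_i\neq0$ and $a_j\neq0$ for all $j\neq i$. Indeed, take the index with $a_i=0$ if there is one, and any index with $b_i\ne0$ otherwise. Let $\chi=\prod\chi_j$ have small support around the point. By Lemma \ref{oned} $(i)$, $t^{d-1}\prod_{j\neq i}|u_{\chi_j}|^2\leq C$. By Lemma \ref{oned} $(ii)$, $\int|u_{\chi_i}|^2dt\leq C$.

$(ii)$ Let $s=(d+3)/3$. Integration by parts shows that $u_\psi(t,x_d)$ decays rapidly in $t$, uniformly in $x_d$, outside a region $ct\leq|x_d|\leq Ct$. Since $|u_1|\leq1$, it suffices to integrate over $N\leq t\leq C'N$, where $N\geq1$ depends on $x$ and $C'$ does not. There $|u_\psi|^2\leq C/N$. As $(d-1)/2>1$, Lemma \ref{oned} $(iii)$ gives
\begin{align*}
\sup_n\int_N^{C'N}|u_1(t,n)|^{2(d-1)}dt\leq CN^{-\frac{2(d-1)}3}\big(N^{\frac13}+N^{1-\frac{d-1}3}\big)\leq CN^{1-\frac{2d}3}.
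\end{align*}
H\"older's inequality now bounds the integral by $CN^{2s-2}N^{-1}N^{1-2d/3}=C$.
\end{proof}

\section{Geometry of the Fermi surface}\label{geom}

In this section $d=3$, and $J$ is a compact subinterval of $(4,6)$ or of $(6,8)$. Put $E_\l=3-\l/2$, so that
\begin{align*}
M_\l=\{a_1+a_2+a_3=E_\l\},\qquad0<|E_\l|<1\quad(\l\in J).
\end{align*}
Up to permutations and sign changes of the coordinates, the only point of $M_\l$ which is not regular is $(\pi/2,\pi/2,\arccos E_\l)$. These are the points with the slowest Fourier decay in \cite[Section 4]{T2}.

\subsection{Dyadic decomposition}

Write $\x'=(\x_1,\x_2)$ and $\y_j=\x_j-\pi/2$, and let $Q_\k=\{\x'\mid|\y_1|,|\y_2|\leq2\k\}$. Fix a small dyadic number $\k_0$. For $\l\in J$, the part of $M_\l$ above $Q_{\k_0}$ with $0<\x_3<\pi$ is the graph of
\begin{align*}
\varphi_\l(\x')=\arccos(E_\l-a_1-a_2).
\end{align*}
All values of these functions lie in a compact subset of $(0,\pi)\setminus\{\pi/2\}$. Choose smooth functions with values in $[0,1]$ as follows:
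\begin{itemize}
\item $\psi_1=1$ on $\{1/2\leq|\theta|\leq1\}$, with support in $\{1/4\leq|\theta|\leq2\}$;
\item $\psi_2=1$ on $[-1,1]$, with support in $[-2,2]$;
\item $\psi_3=1$ on the compact set above, with support in $(0,\pi)\setminus\{\pi/2\}$.
\end{itemize}
For dyadic $\k\leq\k_0$, set
\begin{align*}
\chi_\k(\x)=\psi_1(\y_1/\k)\psi_2(\y_2/\k)\psi_3(\x_3),\qquad P_\k(\l)=P_{\chi_\k}(\l).
\end{align*}
By Lemma \ref{oned}, the three factors of $U_{\chi_\k}$ satisfy, in order, $|u|^2\leq C(\k t)^{-1}$, $\int|u|^2dt\leq C\k$ and $|u|^2\leq Ct^{-1}$. Hence $A_2(\chi_\k)\leq C$ uniformly in $\k$, and Proposition \ref{planch} yields
\begin{align}\label{S4}
\|wP_\k(\cdot)w\|_{L^4(\re;\Sc^4)}\leq C\|w\|_4^2.
\end{align}
This cannot be summed over $\k$. We shall gain a power of $\k$ in the operator norm.

\subsection{Transversality of different energies}

For $\l\in J$ and $f\in L^2(Q_\k)$, define
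\begin{align*}
T_\l f(x)=\int_{Q_\k}e^{i(x'\cdot\x'+x_3\varphi_\l(\x'))}f(\x')\Big(\frac{\chi_\k(\x',\varphi_\l(\x'))}{2(2\pi)^3\sin\varphi_\l(\x')}\Big)^{1/2}d\x'.
\end{align*}
The last factor is uniformly bounded. Since $\pa_{\x_3}h_0=2b_3$, we have $wP_\k(\l)w=(wT_\l)(wT_\l)^*$.

The next lemma is the standard bilinear $L^2$ estimate for transversal surfaces (compare \cite{TVV}), applied to two different Fermi surfaces.

\begin{lem}\label{bilin}
There is $C_0\geq1$ such that, for $\l,\mu\in J$ with $|\l-\mu|\geq C_0\k$,
\begin{align*}
\|T_\l f\cdot T_\mu g\|_2^2\leq\frac{C\k}{|\l-\mu|}\|f\|_{L^2}^2\|g\|_{L^2}^2.
\end{align*}
\end{lem}

\begin{proof}
On $Q_\k$,
\begin{align*}
\pa_1\varphi_\l=-\frac{b_1}{\sin\varphi_\l}=-(1-E_\l^2)^{-1/2}+O(\k).
\end{align*}
The leading term has nonzero derivative in $\l$ on $J$, because $E_\l\ne0$. So if $C_0$ is large, then
\begin{align}\label{trans}
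|\pa_1\varphi_\l(\x')-\pa_1\varphi_\mu(\zeta')|\geq c|\l-\mu|\qquad(\x',\zeta'\in Q_\k).
\end{align}
Write $T_\l f\cdot T_\mu g$ as an integral over $(\x',\zeta')$, and fix $\zeta_2$. Consider the map
\begin{align*}
(\x_1,\x_2,\zeta_1)\mapsto\big(\x_1+\zeta_1,\ \x_2+\zeta_2,\ \varphi_\l(\x')+\varphi_\mu(\zeta')\big).
\end{align*}
The absolute value of its Jacobian is the left side of \eqref{trans}. It is injective, since its third component is strictly monotone in $\x_1$ when the first two are fixed. Its image lies in a fundamental domain of $\T^3$. Changing variables and using Parseval's identity, we bound the $l^2$ norm of the integral in $(\x_1,\x_2,\zeta_1)$ by
\begin{align*}
C|\l-\mu|^{-1/2}\|f\|_{L^2}\|g(\cdot,\zeta_2)\|_{L^2}.
\end{align*}
Now integrate in $\zeta_2$, over an interval of length $4\k$, and apply the Cauchy--Schwarz inequality.
\end{proof}

We next separate close and distant pairs of energies, in the manner of C\'ordoba's argument for the Kakeya maximal function \cite{Co}.

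\begin{prop}\label{gain}
For finitely supported $w\geq0$,
\begin{align*}
\|wP_\k(\cdot)w\|_{L^2(J;B(l^2))}\leq C\k^{1/4}\|w\|_4^2.
\end{align*}
\end{prop}

\begin{proof}
Let $\phi\geq0$ with $\|\phi\|_{L^2(J)}=1$. We have $\|wP_\k(\l)w\|=\|wT_\l\|^2$, and $wT_\l$ is norm continuous in $\l$. Hence $\int_J\phi\|wP_\k w\|d\l$ is the supremum of $\sum_xw(x)^2F(x)$, where
\begin{align*}
F(x)=\int_J\phi(\l)|T_\l f_\l(x)|^2d\l
\end{align*}
and $\l\mapsto f_\l$ runs over the step functions with values in the unit sphere of $L^2(Q_\k)$. It is therefore enough to prove $\|F\|_2\leq C\k^{1/4}$.

Divide $J$ into consecutive intervals $I$ of length $\k$, the last one possibly shorter. Write $F=\sum_IF_I$ accordingly. For any finitely supported $\tilde w\geq0$, \eqref{S4} gives
\begin{align*}
\sum_x\tilde w(x)^2F_I(x)\leq\int_I\phi(\l)\|\tilde wP_\k(\l)\tilde w\|\,d\l\leq C\|\phi\|_{L^{4/3}(I)}\|\tilde w^2\|_2.
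\end{align*}
By duality and H\"older's inequality,
\begin{align}\label{near}
\|F_I\|_2\leq C\k^{1/4}\|\phi\|_{L^2(I)}.
\end{align}

Expand $\|F\|_2^2=\sum_{I,I'}\jap{F_I,F_{I'}}$. Each $I$ has a bounded number of $I'$ within distance $C_0\k$. By \eqref{near}, these pairs contribute at most $C\sum_I\|F_I\|_2^2\leq C\k^{1/2}$. By Lemma \ref{bilin} and Young's inequality, the other pairs contribute at most
\begin{align*}
C\k\iint_{\l,\mu\in J,\ |\l-\mu|\geq C_0\k}\frac{\phi(\l)\phi(\mu)}{|\l-\mu|}\,d\l\,d\mu\leq C\k\log(1/\k).
\end{align*}
Thus $\|F\|_2^2\leq C\k^{1/2}$.
\end{proof}

\section{Proof of Theorem \ref{key}}

Signed permutations of the coordinates preserve $h_0$ and the $l^p$ norms. So a bound for $P_\chi$ also holds for the images of $\chi$ under these maps. Also, Schatten norms are monotone on positive matrices. Hence, if $\sum_\nu\chi_\nu\geq1$ almost everywhere on $M_\l$, then
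\begin{align}\label{cover}
\|wP(\l)w\|_{\Sc^m}\leq\sum_\nu\|wP_{\chi_\nu}(\l)w\|_{\Sc^m}.
\end{align}
If every $\x_j$ belongs to $\frac\pi2\ze$, then $h_0(\x)\in2\ze$. Therefore $\max_j|a_jb_j|$ is bounded below by a positive constant on the compact set $h_0^{-1}(J)$.

\medskip\noindent\emph{The case $d\geq4$.} We can choose $\psi$ as in Proposition \ref{Abound} $(ii)$ with $\sum_j\psi(\x_j)\geq1$ on $h_0^{-1}(J)$. The theorem follows from \eqref{cover} and Proposition \ref{planch}, since $L^{2s_d}(J;\Sc^{2s_d})\subset L^2(J;\Sc^m)$.

\medskip\noindent\emph{The case $d=2$, and the case $d=3$ with $J\cap[4,8]=\emptyset$.} Every point of $h_0^{-1}(J)$ is regular. We use finitely many cutoffs from Proposition \ref{Abound} $(i)$ and conclude in the same way.

\medskip\noindent\emph{The case $d=3$ with $J\subset(4,6)$ or $J\subset(6,8)$.} Remove from $h_0^{-1}(J)$ all images of the open set $\{|\y_1|,|\y_2|<\k_0,\ 0<\x_3<\pi\}$ under signed permutations. What is left is a compact set of regular points, which is treated as before. The removed part of each $M_\l$ is covered, except for finitely many points, by the images of the sets $\{\chi_\k=1\}$.

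Let $\theta=4/m<1$. For any matrix $K$ we have $\|K\|_{\Sc^m}\leq\|K\|_{\Sc^4}^\theta\|K\|^{1-\theta}$. By H\"older's inequality, \eqref{S4} and Proposition \ref{gain},
\begin{align*}
\|wP_\k(\cdot)w\|_{L^2(J;\Sc^m)}\leq C\k^{(1-\theta)/4}\|w\|_4^2.
\end{align*}
This is summable over dyadic $\k\leq\k_0$, and \eqref{cover} completes the proof. \qed

\section{Optimality}

\subsection{An additional scattering channel}

We prove Theorem \ref{main} $(ii)$ with a potential well that guides waves along a widening tube. In the continuum this mechanism for incompleteness is due to Yafaev \cite{Y1}. Potentials with a similar parabolic support appear in \cite{IJ}.

Let $n=d-1$ and write $x=(r,y)\in\ze\times\ze^n$. Choose a real $U\in C_c^\infty(\re^n)$ such that $-\Delta+U$ has an eigenvalue $\mu<0$. Let $\phi$ be a real normalized eigenfunction; it is a Schwartz function. Set
\begin{align*}
\delta(r)=r^{-1/2}\log r,\qquad V(r,y)=\delta(r)^2U(\delta(r)y)\quad(r\geq2),
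\end{align*}
and $V=0$ for $r<2$. Then $\sum|V|^s\leq C\sum_r\delta(r)^{2s-n}$, which is finite for $s>(d+1)/2$.

\medskip\noindent\emph{Existence of $W_\pm$.} The vectors $f$ with $\hat f$ smooth and supported in $\{\sin\x_2\neq0\}$ are dense in $l^2$. For such $f$, integration by parts gives
\begin{align}\label{free}
|e^{-itH_0}f(x)|\leq C_N(1+|t|+|x|)^{-N}\quad\text{if $|x_2|\leq c|t|$ or $|x|\geq C|t|$},
\end{align}
for every $N$. Since $|y|\leq C\sqrt r$ on $\supp V$, this region contains $\supp V$ for large $|t|$. So $\|Ve^{-itH_0}f\|_2$ is integrable, and Cook's method applies.

\medskip\noindent\emph{An approximate solution.} For $v\in(0,2)$, let $k(v)=\arcsin(v/2)$ and $\l(v)=2-2\cos k(v)$. In what follows, $t$ is large, $v=r/t$, and $\delta=\delta(r)$. The phase $S=rk(v)-t\l(v)$ satisfies
\begin{align*}
\pa_tS=-\l,\qquad\pa_rS=k,\qquad\pa_r^2S=\frac1{2t\cos k}.
\end{align*}
For $a\in C_c^\infty((0,2))$, put $\Psi_a(t)=e^{iS}A$, where
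\begin{align*}
A=t^{-1/2}a(v)\,\delta^{n/2}\phi(\delta y)\exp\Big(i\gamma|y|^2-\frac{i\mu}v\int_2^r\delta(\rho)^2d\rho\Big),\qquad\gamma=-\frac{v\delta'}{4\delta}.
\end{align*}
By Riemann sums,
\begin{align}\label{norm}
\jap{\Psi_a(t),\Psi_b(t)}\to\int\bar ab\,dv\qquad(t\to\infty).
\end{align}

Let $\Theta=t^{-1/2}\delta(t)^{n/2}(1+\delta(t)|y|)^{-n}$ for $c't\leq r\leq C't$, and $\Theta=0$ otherwise, with suitable constants depending on $a$. Then $\|\Theta\|_2\leq C$. On $\supp A$ we have $\gamma=O(t^{-1})$ and $\int_2^r\delta^2=O(\log^3t)$. Regarding $r$ and $y$ as real variables and differentiating, we find, for $j\leq2$ and $|\alpha|\leq4$,
\begin{align*}
|\pa_r^jA|\leq C(t^{-1}\log^3t)^j\Theta,\qquad|\pa_y^\alpha A|\leq C\delta(t)^{|\alpha|}\Theta,\qquad|y|^2|A|\leq C\delta(t)^{-2}\Theta.
\end{align*}
These bounds remain true if the left sides are evaluated at distance at most $1$ from $(r,y)$. Moreover,
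\begin{align*}
e^{i(S(t,r\pm1)-S(t,r))}=e^{\pm ik}\Big(1+\frac i{4t\cos k}+O(t^{-2})\Big).
\end{align*}
Taylor's formula therefore gives
\begin{align}\label{expand}
H\Psi_a=e^{iS}\Big(\l A-iv\pa_rA-\frac i{2t}A-\Delta_yA+VA\Big)+O(t^{-2}\log^6t)\Theta,
\end{align}
where $\Delta_y$ is the Laplacian on $\re^n$.

The derivation $L=\pa_t+v\pa_r$ satisfies $Lv=0$ and $L\delta=-4\gamma\delta$. Using these relations and $(-\Delta+U)\phi=\mu\phi$, we compute
\begin{align*}
i\Big(L+\frac1{2t}\Big)A+\Delta_yA-VA=-(L\gamma+4\gamma^2)|y|^2A.
\end{align*}
Here $L\gamma+4\gamma^2=O(t^{-2})$, and $t^{-2}\delta(t)^{-2}=(t\log^2t)^{-1}$. Together with \eqref{expand}, this shows
\begin{align*}
\|(i\pa_t-H)\Psi_a(t)\|_2\leq\frac C{t\log^2t}.
\end{align*}
The right side is integrable, so $Za=\lim_{t\to\infty}e^{itH}\Psi_a(t)$ exists.

\medskip\noindent\emph{Incompleteness.} By \eqref{norm}, $Z$ is isometric. By \eqref{expand}, $\|H\Psi_a(t)-\Psi_{\l a}(t)\|_2\to0$, so $HZa=Z(\l a)$. Comparing moments, we see that the spectral measure of $Za$ is the image of $|a|^2dv$ under $v\mapsto\l(v)$. As $\l'>0$, we get $Za\in\mathcal H_{\mathrm{ac}}(H)$.

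The $l^2$ norm of $\Psi_a(t)$ on $\{|x_2|>ct\}$ tends to zero. With \eqref{free}, this gives
\begin{align*}
\jap{Za,W_+f}=\lim_{t\to\infty}\jap{\Psi_a(t),e^{-itH_0}f}=0
\end{align*}
for a dense set of $f$. Hence $\Ran W_+\neq\mathcal H_{\mathrm{ac}}(H)$. Complex conjugation gives the same conclusion for $W_-$. \qed

\subsection{Exceptional energies}

We prove Theorem \ref{resol} $(ii)$ by a Knapp type construction. For large $R$ and $\theta\in[0,\pi]$, let $\mathcal B_{R,\theta}\subset\re^d$ be the set of vectors $(u+\y_1,\dots,u+\y_{d-1},\zeta)$ with
\begin{align*}
\sum_j\y_j=0,\qquad|\y|\leq R^{-1/3},\qquad|\zeta|\leq R^{-1/2},\qquad|(d-1)u+\zeta\sin\theta|\leq R^{-1}.
\end{align*}
Its volume is comparable to $R^{-(2d+5)/6}$, and its polar body contains a large ball. Hence
\begin{align*}
X_{R,\theta}=\{x\in\ze^d\mid|x\cdot\x|\leq1\text{ for all }\x\in\mathcal B_{R,\theta}\}
\end{align*}
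has cardinality comparable to $R^{(2d+5)/6}$.

Suppose that $|\l-(2d-2\cos\theta)|\leq R^{-1/3}$. Then $\l=h_0(\x^*)$ for a point $\x^*=(\pi/2+k,\dots,\pi/2+k,\theta)$ with $|k|\leq R^{-1/3}$. On $\mathcal B_{R,\theta}$ we have $|u|\leq CR^{-1/2}$, so
\begin{align*}
\sum_j\sin(k+u+\y_j)&=(d-1)(\sin k+u)+O(R^{-1}),\\
-\cos(\theta+\zeta)&=-\cos\theta+\zeta\sin\theta+O(R^{-1}).
\end{align*}
Thus $h_0=\l+O(R^{-1})$ on $\x^*+\mathcal B_{R,\theta}$.

Let $X=X_{R,\theta}$ and $g=1_Xe^{ix\cdot\x^*}$. On $\x^*+\mathcal B_{R,\theta}$ we have $|\hat g|\geq(\cos1)\#X$. Therefore
\begin{align*}
\Im\jap{g,R_0(\l+i/R)g}\geq cR(\#X)^2|\mathcal B_{R,\theta}|\geq c'R\|g\|_2^2.
\end{align*}
Consequently, if $w\geq0$ and $w^2\geq R^{-1}\log R$ on $X$, then $\|wR_0(\l+i/R)w\|\geq c'\log R$.

Now put
\begin{align*}
w^2=\sum_{R}R^{-1}(\log R)1_{Y_R},
\end{align*}
where $R$ runs over the large dyadic numbers. For the first assertion, take $Y_R=X_{R,\theta_R}$, where the sequence $(\theta_R)$ visits each point of a countable dense subset of $[0,\pi]$ infinitely often. Then $w^2\in l^s$ for $s>(2d+5)/6$. For the second, let $Y_R$ be the union of $O(R^{1/3})$ sets $X_{R,\theta}$, chosen so that every $\l\in[2d-2,2d+2]$ is within $R^{-1/3}$ of one of the numbers $2d-2\cos\theta$. Then $\#Y_R\leq CR^{(2d+7)/6}$, so $w^2\in l^s$ for $s>(2d+7)/6$. \qed

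\appendix

\section{Proof of Proposition \ref{stat}}\label{app}

We treat $t\to+\infty$. The other limit follows by replacing $H_j$ by $-H_j$ and taking adjoints in the hypothesis. Let $R_j(z)$, $E_j$ and $\Pi_j$ be the resolvent, the spectral measure and the absolutely continuous projection of $H_j$. Write $z=\l+i\e$ and $B_j(z)=wR_j(z)w$.

The closed sets
\begin{align*}
\Sigma_N=\Big\{\l\ \Big|\ \sup_{0<\e<1}\|B_j(\l+i\e)\|\leq N\text{ for }j=1,2\Big\}
\end{align*}
cover $\re$ up to a null set. By Kato's criterion for smoothness \cite[Theorem XIII.30]{RS}, $\int\|we^{-itH_j}f_j\|^2dt<\infty$ for $f_j\in\Ran E_j(\Sigma_N)$. For such vectors, the derivative of $\jap{e^{-itH_2}f_2,e^{-itH_1}f_1}$ is integrable. By density, the weak limit
\begin{align*}
\Omega=\operatorname*{w-lim}_{t\to\infty}\Pi_2e^{itH_2}e^{-itH_1}\Pi_1
\end{align*}
exists. It is a contraction. We claim that $\|\Omega f\|=\|\Pi_1f\|$ for all $f$.

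Since $\Ran w$ is dense, we may take $f=wg$. Let $f'=wg'$, and set
\begin{align*}
q_\e(\l)=\frac\e\pi\jap{R_2(z)\Pi_2f',R_1(z)\Pi_1f}.
\end{align*}
Abel summation and Plancherel's theorem give $\jap{f',\Omega f}=\lim_{\e\downarrow0}\int q_\e\,d\l$. We may replace $f'$ in this identity by $e^{-i\tau H_2}f'$. By the spectral theorem,
\begin{align*}
\frac\e\pi\int\|(e^{-i\tau H_2}-e^{-i\tau\l})R_2(z)\Pi_2f'\|^2d\l\to0,
\end{align*}
and so
\begin{align}\label{abel}
\jap{f',e^{i\tau H_2}\Omega f}=\lim_{\e\downarrow0}\int e^{i\tau\l}q_\e(\l)\,d\l\qquad(\tau\in\re).
\end{align}

For any vector $u$, the function $\frac\e\pi\|R_j(z)u\|^2$ is the Poisson integral of the spectral measure of $u$. It converges almost everywhere to the density $\rho_u$ of the absolutely continuous part, and it converges in $L^1$ if $u=\Pi_ju$. In particular, the projections $\Pi_j$ do not affect the pointwise limit of $q_\e$. Next,
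\begin{align*}
R_1(z)wg=R_2(z)w(I+\sigma B_1(z))g,\qquad\frac\e\pi wR_2(z)^*R_2(z)w=\frac1\pi\Im B_2(z).
\end{align*}
Put $K_\l=\pi^{-1}\Im B_2(\l+i0)$ and $g_\l=(I+\sigma B_1(\l+i0))g$. For almost every $\l$, we obtain
\begin{align*}
q_\e(\l)\to\jap{g',K_\l g_\l},\qquad\rho_{f'}(\l)=\jap{g',K_\l g'},\qquad\rho_f(\l)=\jap{g_\l,K_\l g_\l},
\end{align*}
where $\rho_f$ refers to $H_1$ and $\rho_{f'}$ to $H_2$. By the Cauchy--Schwarz inequality, $|q_\e|$ is dominated by a family that converges in $L^1$. So $q_\e$ converges in $L^1$ too. By \eqref{abel}, the measure $\jap{f',E_2(\cdot)\Omega f}$ has density $\jap{g',K_\l g_\l}$.

The Cauchy--Schwarz inequality for spectral densities now gives
\begin{align*}
|\jap{g',K_\l g_\l}|^2\leq\jap{g',K_\l g'}\,\rho_{\Omega f}(\l)
\end{align*}
for almost every $\l$, simultaneously for all $g'$ in a countable dense set. Letting $g'\to g_\l$, we get $\rho_f\leq\rho_{\Omega f}$ almost everywhere. Integration gives $\|\Pi_1f\|\leq\|\Omega f\|$, which proves the claim.

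The hypotheses are symmetric in $H_1$ and $H_2$, so also $\|\Omega^*f\|=\|\Pi_2f\|$. Thus $\Omega$ is unitary from $\Ran\Pi_1$ onto $\Ran\Pi_2$. For $f\in\Ran\Pi_1$, we have $\jap{\Omega f,e^{itH_2}e^{-itH_1}f}\to\|f\|^2$, and both vectors have norm $\|f\|$. Hence $e^{itH_2}e^{-itH_1}f\to\Omega f$ in norm. \qed

\end{document}
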